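\documentclass[reqno]{amsart}
\usepackage{amssymb,booktabs,enumitem}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\ord}{ord}

\title[Superintegrable Systems Are Algebraic]{Riemannian Superintegrable Systems of Arbitrary Order and Dimension Are Algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Algebraic geometry is known to govern irreducible non-degenerate second-order superintegrable systems on a fixed analytic Riemannian manifold. We remove all of these restrictions and treat the metric as an unknown. In every dimension $n\ge3$ we prove that a smooth Riemannian system with $2n-1$ independent integrals polynomial in the momenta has real analytic metric and potential. In suitable coordinates near a generic point, the metric, the potential and the integrals are algebraic functions, of a degree bounded in terms of the dimension and the order. Consequently, all such systems of a given dimension and order are parametrised by one finite-dimensional algebraic variety. Their trajectories are algebraic curves, along which time is an elementary function. In Lorentzian signature algebraicity can fail, but only in the presence of a foliation by totally geodesic null hypersurfaces.
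\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kepler needed two equations to describe a planet: a polynomial one for the shape of its orbit, and one involving a circular function for its position at a given time. The same economy recurs throughout the catalogues of classical superintegrable systems. Their metrics, potentials and orbits are given by algebraic formulae, although the definition is purely differential and allows arbitrary smooth functions. This paper shows that on a Riemannian manifold there is no other possibility.

\subsection{Which systems are we concerned with?}

We consider natural Hamiltonians
\begin{equation}\label{eq:H}
	H=g^{ij}(x)p_ip_j+V(x)
\end{equation}
on a manifold of dimension $n\ge3$. Such a Hamiltonian is \emph{(maximally) superintegrable of order at most $d$} if it has $2n-1$ functionally independent integrals which are polynomials of degree at most $d$ in the momenta. To classify these systems means to solve an overdetermined non-linear system of partial differential equations for the metric, the potential and the coefficients of the integrals.

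\subsection{State-of-the-art}

Second-order systems are well understood in dimension two and, if non-degenerate and conformally flat, in dimension three \cite{KKM,CK}. Miller, Post and Winternitz proposed algebraic geometry as the route to higher dimensions \cite{MPW}. Kress, Sch\"obel and Vollmer made this precise in \cite{KSV1}, the starting point of the present work. They proved that, for a fixed analytic metric, the irreducible non-degenerate second-order systems form a quasi-projective variety, and they gave explicit equations for the so-called abundant systems in constant curvature. The theory has since been connected with conformal geometry \cite{KSV2}, Frobenius structures \cite{Vo} and tractor calculus \cite{GGK}, always in order two.

Classifications in higher order mostly concern surfaces and assume separability or a linear integral \cite{Gr,MS}. The closest general result is due to Matveev \cite{Ma}. He proved that on a superintegrable surface the Poisson bracket of two integrals is an algebraic function of the integrals. He also conjectured that the metric is real analytic and proved a special case of this. In dimensions $n\ge3$ we know of no published result that excludes arbitrary functions from a general superintegrable Riemannian metric, even in order two.

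\subsection{First result: Superintegrable systems are algebraic}

Let $g$ be a smooth Riemannian metric and let \eqref{eq:H} be superintegrable of order at most $d$. \emph{We prove that every point of an open and dense subset has a chart in which the metric, the potential and the integrals are algebraic functions, of a degree bounded in terms of $n$ and $d$ alone} (Theorem~\ref{thm:main}). Moreover, $g$ and $V$ are real analytic on the whole manifold (Theorem~\ref{thm:analytic}). The latter is the statement of Matveev's conjecture in all dimensions $n\ge3$, with a potential included.

\subsection{Second result: One variety for all metrics}

\emph{At their generic points, all Riemannian superintegrable systems of dimension $n$ and order at most $d$ are parametrised by a single real algebraic variety} (Theorem~\ref{thm:variety}). They therefore fall into finitely many families with finitely many parameters, and each system is determined by a jet of bounded order. Table~\ref{tab} compares this with the variety of \cite{KSV1}.

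\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
\toprule
 & \cite{KSV1} & Theorem~\ref{thm:variety}\\
\midrule
metric & fixed and analytic & unknown and smooth\\
order & two & arbitrary\\
further hypotheses & irreducible, non-degenerate & none\\
\bottomrule
\end{tabular}
\medskip
\caption{The scope of the two classification varieties}\label{tab}
\end{table}

\subsection{Third result: A Kepler equation}

By the first result, generic trajectories are algebraic curves, so time is an abelian integral along them. \emph{We prove that this integral is elementary} (Theorem~\ref{thm:kepler}). It has the form
\[
	t-t_0=f_0+\sum_jc_j(H)\log f_j
\]
with algebraic functions $f_j$ on phase space and algebraic functions $c_j$ of the energy.

\subsection{Why does the signature matter?}

Lorentzian plane waves are superintegrable of order two and contain an arbitrary function (Section~\ref{sec:examples}). A proof must therefore isolate what goes wrong for them. To every holomorphic superintegrable system we attach finitely many hypersurfaces in phase space, its \emph{polar divisors}, and show that a system without them is algebraic. Each polar divisor turns out to be given by a null vector field. The main step is to prove that these null vectors are mutually orthogonal. For a definite metric this leaves none, essentially because a complex null vector is never orthogonal to its conjugate. For a Lorentzian metric it leaves at most one (Theorem~\ref{thm:lorentz}).

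Several tools are adapted from other subjects. Section~\ref{sec:siegel} combines Siegel's counting argument \cite{Si} with a multiplicity estimate along chains of the kind used by Nadel \cite{Na}; see \cite{Bo} for related criteria. Lemma~\ref{lem:residues} is a version of Zariski's argument for divisorial valuations. K\"ahler differentials of a differential field are used as in the work of Ax \cite{Ax}. Recovering a point from the family of trajectories through it is the basic idea of twistor theory \cite{Hi}.

\subsection{Perspectives}

Our degree bound comes from a compactness argument and is not explicit, and we do not list the components of the variety. What the results provide is the assurance that, for each $n$ and $d$, a complete list exists, is finite and consists of algebraic formulae.

\subsection*{Structure of the paper}

Section~\ref{sec:preliminaries} fixes the setting and Section~\ref{sec:siegel} compares functional with algebraic dependence. Polar divisors are introduced in Section~\ref{sec:polar} and shown to be orthogonal in Section~\ref{sec:pairs}. The three results are proved in Sections~\ref{sec:algebraic}, \ref{sec:variety} and~\ref{sec:kepler}. Section~\ref{sec:examples} contains examples.

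\section{Preliminaries}\label{sec:preliminaries}

\subsection{Superintegrable systems}

We write
\[
	X_fh=\{f,h\}=\sum_i\Bigl(\frac{\partial f}{\partial p_i}\frac{\partial h}{\partial x^i}-\frac{\partial f}{\partial x^i}\frac{\partial h}{\partial p_i}\Bigr).
\]
An \emph{integral} is a function $K$, polynomial in the momenta, with $\{H,K\}=0$.

\begin{definition}
A \emph{superintegrable system of order at most $d$} consists of a Hamiltonian \eqref{eq:H} and integrals $K_1=H,K_2,\dots,K_{2n-1}$ of degree at most $d$ whose differentials are independent on a dense subset of phase space. Its \emph{coefficients} in a chart are the coefficients of the $K_\alpha$ as polynomials in $p$. They include $g^{ij}$ and $V$.
\end{definition}

Unless stated otherwise, $n\ge3$.

\subsection{Differential fields}

All fields have characteristic zero. A differential field carries $n$ commuting derivations $\partial_i$. We use three standard facts.
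\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Let $k$ be a differential field with constants $C$, and let $\delta\colon k\to\Omega_{k/C}$ be the universal derivation. Elements of $k$ are algebraically independent over $C$ if and only if their images under $\delta$ are linearly independent over $k$. The rule $\partial_i(a\,\delta b)=\partial_ia\,\delta b+a\,\delta\partial_ib$ defines commuting operators on $\Omega_{k/C}$; see \cite{Ax}.
\item\label{D2} A differential field that is finitely generated over $\mathbb Q$ as a differential field embeds into the field of meromorphic functions on a ball in $\C^n$, with $\partial_i=\partial/\partial x^i$. This is Seidenberg's Embedding Theorem \cite{Se}, \cite[Theorem~1]{PPR}.
\item\label{D3} If $k_1\subset k$ are differential fields, then $k_1$ and the constants of $k$ are linearly disjoint over the constants of $k_1$ \cite[Chapter~II, \S1]{Ko}.
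\end{enumerate}

\subsection{Holomorphic systems and divisors}

Up to and including Section~\ref{sec:holomorphic}, the system is holomorphic on a ball $U\subset\C^n$ and $g$ is merely non-degenerate. Let $k$ be the algebraic closure of the field of meromorphic functions on $U$. Finitely many elements of $k$ can be regarded as holomorphic functions on a smaller ball, and an irreducible polynomial in $k[p]$ remains irreducible at a generic point of that ball. We shrink $U$, and thereby enlarge $k$, whenever convenient.

Let $\cR\subset k[p]$ be the ring of all integrals and $\cF$ its field of fractions. Both are closed under the Poisson bracket. A \emph{divisor} $D$ is the zero set of an irreducible polynomial in $k[p]$. We write $\cF_D$ for the \emph{residue field}, which consists of the restrictions to $D$ of those elements of $\cF$ that have no pole along $D$. We also use the divisor at infinity of the fibres, along which the order of a function is minus its degree in $p$. Its residue field $\cF_\infty$ consists of quotients of leading forms of integrals of equal degree.

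The field $X_H$ can only vanish where $p=0$. It is tangent to every divisor on which a non-zero integral vanishes.

\section{Functional and algebraic dependence}\label{sec:siegel}

\subsection{Tame foliations}

\begin{definition}
\begin{enumerate}
\item A field of meromorphic functions has the \emph{Siegel property} if functionally dependent elements of it are always algebraically dependent over $\C$.
\item Let $f=(f_1,\dots,f_s)$ be meromorphic functions on a connected complex manifold. A holomorphic foliation is \emph{tame} for $f$ if each point of an open and dense subset has a foliation chart and a constant $c$ with
\[
	\bigl|\ord_z\Psi(f)-\ord_{z'}\Psi(f)\bigr|\le c\deg\Psi
\]
for all $z,z'$ in a common plaque and all complex polynomials $\Psi$ with $\Psi(f)\ne0$. It is tame for a field if it is tame for every finite subset.
\end{enumerate}
\end{definition}

The foliation \emph{generated} by several foliations is the one spanned, near a generic point, by their tangent vector fields and all iterated Lie brackets.

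\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item A foliation along whose leaves $f$ is constant is tame.
\item Let the manifold be open in a hypersurface $\Delta(b,t)=0$, where $\Delta$ is holomorphic in $b$, polynomial in $t\in\C^m$ and irreducible for generic $b$. If $f$ is rational in $t$, then the foliation $b=\mathrm{const}$ is tame. Families of affine spaces are included as hyperplanes.
\item The foliation generated by finitely many tame foliations is tame.
\item If tame foliations generate the tangent bundle and $f_1,\dots,f_s$ are functionally dependent, then they are algebraically dependent.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. For (ii), put $e=\deg\Delta$ and $N=\deg\Psi$. We may assume that $\Delta$ is monic of degree $e$ in $t_m$, and work where $\partial\Delta/\partial t_m$ and the denominators of $f$ do not vanish. Up to a unit, $\Psi(f)$ is a polynomial $w$ in $t$ of degree at most $c_0N$. Reduce $w$ modulo $\Delta$ and expand
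\[
	w=\sum_\beta(b-b_0)^\beta w_\beta(t).
\]
Let $\mu$ be the least $|\beta|$ with $w_\beta\ne0$. Such a $w_\beta$ has degree less than $e$ in $t_m$, so it does not vanish identically on the irreducible fibre over $b_0$. By B\'ezout's Theorem its order at a smooth point of that fibre is at most $c_0eN$. Hence $\mu\le\ord_zw\le\mu+c_0eN$ along the fibre.

For (iii), let the generated foliation have dimension $m$ near a generic point $z_0$. As in the Chow--Rashevskii Theorem, there are vector fields $Y_1,\dots,Y_m$, each tangent to one of the given foliations, such that $t\mapsto\Phi_t(z_0)$ has rank $m$ at some arbitrarily small $t^0$, where $\Phi_t=e^{t_mY_m}\cdots e^{t_1Y_1}$. The points $\Phi_{t^0}^{-1}\Phi_t(z)$ then fill a neighbourhood of $z$ in its leaf, uniformly for $z$ near $z_0$. So two points of a small plaque are joined by $2m$ steps along tame foliations.

In (iv), fix a generic point $z$. By (iii) we may compare $z$ with a nearby point where $\Psi(f)$ does not vanish, and obtain $\ord_z\Psi(f)\le c\deg\Psi$. Near $z$ the map $f$ has constant rank $r<s$. The space of all $\Psi(f)$ with $\deg\Psi\le N$ therefore injects into the jets of order $cN$ in $r$ variables, and has dimension $O(N^r)$. For algebraically independent $f_i$ this dimension would grow like $N^s$.
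\end{proof}

\subsection{Residue fields}

\begin{proposition}\label{prop:siegel}
\begin{enumerate}
\item The fields $\cF$ and $\cF_\infty$ have the Siegel property. In particular, the $K_\alpha$ form a transcendence basis of $\cF$ over $\C$.
\item Suppose that $X_H$ is tangent to a divisor $D$ and that $\cF_D$ lacks the Siegel property. Then $D=\{P=0\}$, where
\begin{equation}\label{eq:P}
	P=g^{ij}u_{,i}\,p_j
\end{equation}
for a non-constant function $u(x)$, and the foliation $u=\mathrm{const}$ of $D$ is tame for $\cF_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
The trajectories and the cotangent fibres are tame for $\cF$. They generate the tangent bundle, because $[\partial/\partial p_i,X_H]$ projects to $2g^{ij}\partial_j$. Leading forms of integrals are integrals of the geodesic flow, so the same argument applies to $\cF_\infty$.

On $D$, the trajectories and the fibres are tame for $\cF_D$. By hypothesis the foliation they generate has a non-constant local first integral $u$. It depends on $x$ only, and $X_Hu=2P$ vanishes on $D$. Hence $D=\{P=0\}$. This determines $du$ up to a factor, so the generated foliation is $u=\mathrm{const}$.
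\end{proof}

\begin{lemma}\label{lem:residues}
Let $D$ be a divisor, possibly at infinity, along which some non-zero element of $\cF$ vanishes. If $\cF_D$ has the Siegel property, then it contains $2n-2$ functionally independent elements.
\end{lemma}

\begin{proof}
Choose $t\in\cF$ of least positive order along $D$, so that all orders of elements of $\cF$ are multiples of this one. There exist $a_1,\dots,a_{2n-2}\in\cF$ of order zero with
\[
	\Theta=\frac{dt}t\wedge da_1\wedge\dots\wedge da_{2n-2}\ne0.
\]
Any such form has at most a simple pole along $D$. Choose the $a_i$ so that its order is minimal, and suppose that their restrictions to $D$ are dependent. Let $\Psi$ be a polynomial relation of least degree between these restrictions, and assume that it involves the first variable. Then $\Psi_{,1}(a)$ has order zero, while $\Psi(a)$ has the order of $t^j$ for some $j>0$. Replacing $a_1$ by $\Psi(a)/t^j$ multiplies $\Theta$ by $\Psi_{,1}(a)/t^j$. This contradicts minimality.
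\end{proof}

The proofs of Proposition~\ref{prop:siegel}(i) and Lemma~\ref{lem:residues} are also valid for $n=2$. We use this in Lemma~\ref{lem:surface}.

\section{The polar divisors of a superintegrable system}\label{sec:polar}

Let $k'$ be the field of fractions of the symmetric algebra of $\Omega_{k/\C}$ over $k$. By~\ref{D1} it is a differential field, and $\delta\colon k\to k'$ commutes with the $\partial_i$. Setting $\delta p_i=0$, we obtain a derivation $k(p)\to k'(p)$ with
\begin{equation}\label{eq:leibniz}
	\delta\{f,h\}=\{\delta f,h\}+\{f,\delta h\}.
\end{equation}
Vector fields and forms on phase space may from now on have coefficients in $k'(p)$. The symbol $d$ denotes the ordinary differential in $x$ and $p$.

Choose vector fields $Y_\alpha$, rational in $p$, such that the matrix $(Y_\alpha K_\beta)$ is the identity, and put $Y=\sum_\alpha(\delta K_\alpha)Y_\alpha$. The derivations $Y$ and $\delta$ agree on a transcendence basis of $\cF$. Hence
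\begin{equation}\label{eq:Y}
	YK=\delta K\qquad\text{for all }K\in\cF.
\end{equation}
This determines $Y$ up to a multiple of $X_H$.

\begin{definition}
A divisor is \emph{polar} if the bivector $Y\wedge X_H$ has a pole along it, that is, if no solution of \eqref{eq:Y} is regular along it.
\end{definition}

The denominators of $Y\wedge X_H$ lie in $k[p]$, so the polar divisors account for all its poles. They do not change when $U$ is shrunk. The definition uses the given coordinates, but the properties we derive in Propositions~\ref{prop:polar} and~\ref{prop:factors} do not.

Define a one-form $\sigma$ by $\sigma(X_f)=Yf$ for all functions $f$. It is determined modulo $dH$, that is, as a form on the energy levels.

\begin{lemma}\label{lem:closed}
The form $\sigma$ is closed on the energy levels.
\end{lemma}

\begin{proof}
The fields $X_K$ with $K\in\cR$ span the tangent spaces of the levels. By \eqref{eq:leibniz} and \eqref{eq:Y},
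\[
	d\sigma(X_K,X_L)=\{K,\delta L\}-\{L,\delta K\}-\delta\{K,L\}=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:polar}
There is a non-zero integral $J$ that vanishes on all polar divisors. Each polar divisor $D$ has the following properties.
\begin{enumerate}
\item The field $\cF_D$ lacks the Siegel property. Thus $D=\{P=0\}$, with $P$ and $u$ as in Proposition~\ref{prop:siegel}(ii).
\item The vector field $X_P$ annihilates $\cF_D$.
\item For some one-form $\chi$,
\begin{equation}\label{eq:kundt}
	g(du,du)=0,\qquad\nabla du=du\otimes\chi+\chi\otimes du,\qquad g(du,dV)=0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Define $J$ by $dK_1\wedge\dots\wedge dK_{2n-1}=J\,\iota_{X_H}\mathrm{vol}$, where $\mathrm{vol}$ is the Liouville form. It is polynomial in $p$, since the components of $X_H$ have no common factor, and it is an integral by Liouville's Theorem. Where $J\ne0$ the $Y_\alpha$ can be chosen regular. Hence $J$ vanishes on $D$, and $X_H$ is tangent to $D$.

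(i) Suppose that $\cF_D$ has the Siegel property. Take $t$ and $a_i$ from the proof of Lemma~\ref{lem:residues}, and let $\Delta$ be the equation of $D$. The forms $\Delta\,dt/t$ and $da_i$ are regular and independent along $D$. The values $\Delta\,\delta t/t$ and $\delta a_i$ which they must take on $Y$ are regular too. Since $t$ and the $a_i$ form a transcendence basis, \eqref{eq:Y} has a regular solution, a contradiction.

(ii) As $n\ge3$, the function $H$ is not constant on the fibres of $D$. Complete $P$ and $H$ by functions $w_l$ to coordinates at the generic point of $D$. Modulo $dH$, write
\begin{equation}\label{eq:pole}
	\sigma=P^{-s}\Bigl(\tilde A\,\frac{dP}P+\sum_l\tilde\gamma_l\,dw_l\Bigr)
\end{equation}
with $\tilde A$ and $\tilde\gamma_l$ regular along $D$ and $s\ge0$ minimal. Then $\tilde A|_D\ne0$. For $s=0$ this holds because $D$ is polar. For $s>0$ it follows from minimality, since closedness gives $s\tilde\gamma_l=-\partial\tilde A/\partial w_l$ on $D$. Now let $a\in\cF$ be regular along $D$. Then $\sigma(X_a)=\delta a$ is regular, and its coefficient of $P^{-s-1}$ is $\tilde A\{a,P\}|_D$. Hence $\{a,P\}|_D=0$.

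(iii) By (ii) the orbits of $X_P$ in $D$ are tame. By (i) and Lemma~\ref{lem:tame} they must be tangent to the foliation $u=\mathrm{const}$. This means $X_Pu=g(du,du)=0$. The other two equations say that $P$ divides $\{H,P\}$.
\end{proof}

\section{Pairs of polar divisors}\label{sec:pairs}

\subsection{Initial terms}

Let $D=\{P=0\}$ be polar. Let $\Gamma=\{P=Q=0\}$, where $Q\in k[p]$ is irreducible on $D$, and suppose that $X_H$ is tangent to $\Gamma$ but $X_P$ is not. Then $\phi=\{P,Q\}$ does not vanish on $\Gamma$, and $X_P,X_Q,X_H$ are independent there. Complete $P,Q,H$ by functions $w_l$ to coordinates at the generic point of $\Gamma$. Let $\cO$ be the local ring of $k'[p]$ at $\Gamma$.

Give $P$ and $Q$ rationally independent positive weights $a$ and $b$. Every non-zero $f\in k'(p)$ then has an \emph{initial term} $f_0P^iQ^j$, where $f_0$ is a non-zero rational function on $\Gamma$. For $f\in\cO$ it is the term of least weight in the Taylor expansion, and initial terms are multiplicative. We call $(i,j)$ the \emph{exponent} of $f$. If $b/a$ is small, $i$ is the order of $f$ along $D$ and $j$ is the order of $(f/P^i)|_D$ along $\Gamma$.

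Modulo $dH$, write
\[
	\sigma=A\,\frac{dP}P+B\,\frac{dQ}Q+\sum_l\gamma_l\,dw_l.
\]
The exponent $(i,j)$ of $\sigma$ is the exponent of least weight among $A,B,\gamma_l$. We denote by $A_0,B_0,\gamma_{l0}$ the coefficients of $P^iQ^j$ in these functions.

\begin{lemma}\label{lem:slope}
Let $K$ be a non-zero integral vanishing on $D$, with exponent $(m,m')$. If $b/a$ is small enough, then $(A_0,B_0)$ is a non-zero multiple of $(m,m')$, and $(i,j)$ is a non-positive multiple of $(m,m')$.
\end{lemma}

\begin{proof}
The coefficient of $P^iQ^j$ in $d\sigma=0$ gives
\[
	jA_0=iB_0,\qquad i\gamma_{l0}=\partial A_0/\partial w_l,\qquad j\gamma_{l0}=\partial B_0/\partial w_l.
\]
So if $(i,j)\ne(0,0)$, then $(A_0,B_0)$ is a non-zero multiple of $(i,j)$.

For small $b/a$ we have $i=-s$, with $s$ as in \eqref{eq:pole}. If $s>0$, then $ai+bj<0$. If $s=0$, then $A|_D\ne0$, and $Q\,\partial A/\partial Q=P\,\partial B/\partial P$ vanishes on $D$. Thus $A|_D$ has order zero along $\Gamma$. It follows that $j\le0$, and that $A_0\ne0$ if $j=0$. In all cases $ai+bj\le0$ and $(A_0,B_0)\ne(0,0)$.

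Let $K_0P^mQ^{m'}$ be the initial term of $K$. Up to terms of weight at least $am+bm'-\max(a,b)$, we have
\[
	\frac{X_KP}P\equiv-\frac\phi P\frac{\partial K}{\partial Q},\qquad
	\frac{X_KQ}Q\equiv\frac\phi Q\frac{\partial K}{\partial P},\qquad
	X_Kw_l\equiv0,\qquad\delta K\equiv0.
\]
The monomial $P^{i+m-1}Q^{j+m'-1}$ has smaller weight than this bound. Its coefficient in the equation $\sigma(X_K)=\delta K$ gives $\phi K_0(mB_0-m'A_0)=0$. This is the first claim, and the second follows because $ai+bj\le0$.
\end{proof}

The lemma says that a vertex of the Newton polygon of $\sigma$ lies opposite a vertex of the polygon of $K$. We now apply it at both ends of these polygons.

\begin{proposition}\label{prop:factors}
Let $D=\{P=0\}$ be polar, let $K$ be an integral vanishing to order $m>0$ along $D$, and put $\kappa=(K/P^m)|_D$. Then $X_P$ is tangent to every component of $\{\kappa=0\}$. Consequently $X_P\kappa=\mu\kappa$ for some $\mu\in k$.
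\end{proposition}

\begin{proof}
The last claim follows from the first, as $X_P$ does not raise degrees in $p$. Suppose that $X_P$ is not tangent to a component $\Gamma$. Since $P$ divides $X_HP$ and $X_HK=0$, the polynomial $\kappa$ divides $X_H\kappa$. So $X_H$ is tangent to $\Gamma$, and Lemma~\ref{lem:slope} applies with $m,m'>0$.

\emph{Step 1: Exactly one other polar divisor contains $\Gamma$.} By the lemma, either $j<0$, or $(i,j)=(0,0)$ and $B_0\ne0$. If $D$ were the only polar divisor containing $\Gamma$, then $A$, $B/Q$ and $\gamma_l$ would lie in $\cO[1/P]$, which excludes both cases. Hence $\Gamma=D\cap D'$ for another polar divisor $D'=\{P'=0\}$, with function $u'$. From now on we take $Q=P'$.

If $\nabla u$ and $\nabla u'$ were orthogonal, \eqref{eq:kundt} would show that their Lie bracket lies in their span. Then $\{P,P'\}$ would vanish on $\Gamma$. So they span a non-degenerate plane. Such a plane contains only two null lines, and therefore no third polar divisor contains $\Gamma$. In particular, $A,B,\gamma_l\in\cO[1/(PP')]$.

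\emph{Step 2: All Newton polygons have a single vertex.} Let $L$ be any non-zero integral divisible by $PP'$. Denote the exponents of $L$ and $\sigma$ by $(m_1,m_1')$ and $(i_1,j_1)$ when $b/a$ is small, and by $(m_2,m_2')$ and $(i_2,j_2)$ when $a/b$ is small. As all functions involved lie in $\cO[1/(PP')]$,
\begin{equation}\label{eq:convex}
	0<m_1\le m_2,\qquad0<m_2'\le m_1',\qquad i_1\le i_2,\qquad j_2\le j_1.
\end{equation}
Apply Lemma~\ref{lem:slope} to $D$ and to $D'$. By \eqref{eq:convex}, the numbers $i_1,j_1,i_2,j_2$ are then all negative or all zero. In the first case
\[
	\frac{m_1'}{m_1}=\frac{|j_1|}{|i_1|}\le\frac{|j_2|}{|i_2|}=\frac{m_2'}{m_2}.
\]
In the second case $A,B\in\cO$, and both $m_1'/m_1$ and $m_2'/m_2$ equal $(B/A)|_\Gamma$. Either way \eqref{eq:convex} forces $(m_1,m_1')=(m_2,m_2')$. Hence $L$ is a unit of $\cO$ times $P^lP'^{\,cl}$, where $c>0$ does not depend on $L$.

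Every non-zero element of $\cF$ is a quotient of two such integrals, as we can multiply numerator and denominator by $J$. So it has the same form, with $l\in\mathbb Z$. Thus an element of $\cF$ is regular along $D$ if and only if it is regular along $D'$, and it is then regular at the generic point of $\Gamma$.

\emph{Step 3: A contradiction.} Let $\cF_\Gamma$ be the field of restrictions of these elements to $\Gamma$. Inside $D$, the field $X_P$ is transverse to $\Gamma$ and annihilates both $u$ and $\cF_D$. Hence $\cF_D$ is the pullback of $\cF_\Gamma$ under the local projection $D\to\Gamma$ along $X_P$. This projection preserves $u$ and orders of vanishing, so the foliation $u=\mathrm{const}$ of $\Gamma$ is tame for $\cF_\Gamma$. The same argument on $D'$ shows that $u'=\mathrm{const}$ is tame. The two foliations generate the tangent bundle of $\Gamma$. Therefore $\cF_\Gamma$, and with it $\cF_D$, has the Siegel property. This contradicts Proposition~\ref{prop:polar}(i).
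\end{proof}

\subsection{An auxiliary lemma on surfaces}

\begin{lemma}\label{lem:surface}
Let $G=\lambda(u_1,u_2)\,p_1p_2$ with $\lambda\ne0$, and let $\cW$ be the ring of functions polynomial in $p_1,p_2$ that are annihilated by some power of $X_G$. Suppose that $\cW$ contains four independent functions. Then the residue field of $\operatorname{Frac}\cW$ along $D=\{p_2=0\}$ has transcendence degree three and contains three functionally independent elements.
\end{lemma}

\begin{proof}
The ring $\cW$ is graded by degree in the momenta and closed under brackets. As $X_G$ cannot annihilate four independent functions, there is a homogeneous $f$ with $X_Gf\ne0=X_G^2f$. Then $T=f/X_Gf$ has degree $-1$ and satisfies $X_GT=1$. Let $\cE$ be the field of fractions of the integrals of $G$. Induction on the order of nilpotency gives $\cW\subset\cE[T]$. Hence $G$ is superintegrable, $\operatorname{Frac}\cW=\cE(T)$, and the kernel of $X_G$ on this field is $\cE$. By Proposition~\ref{prop:siegel}(i), $\cE(T)$ has transcendence degree four. As $G$ vanishes on $D$, the residue field has transcendence degree at most three.

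On $D$ we have $X_G=\lambda p_1\,\partial/\partial u_2$. So $\cE_D$ is generated by restrictions of homogeneous elements, and these have the form $b(u_1)p_1^l$. If two functions are regular along $D$ with restrictions independent of $u_2$, then their bracket restricts to the bracket in $(u_1,p_1)$.

The field $\cE$ contains two independent elements of degree zero. Their bracket has degree $-1$. It is non-zero, since otherwise they and $G$ would be three independent functions in involution. Dividing it by a power of $G$, we find an element of $\cE$ restricting to $b(u_1)p_1^l\ne0$ with $l$ odd. If all restrictions of degree zero were constant, $\cE_D$ would be algebraic over $\C(bp_1^l)$. It would then have the Siegel property, contradicting Lemma~\ref{lem:residues}. So some $I\in\cE$ of degree zero restricts to a non-constant function $a(u_1)$. From the identity
\[
	\{bp_1^l,a\}=l\,bp_1^l\cdot a'/p_1
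\]
we obtain an element $I'\in\cE$ of degree $-1$ that restricts to $a'/p_1$.

Suppose that $T$ has a pole of order $m>0$ along $D$. The function $\beta=(G^mT)|_D$ has degree $2m-1$. It is independent of $u_2$, because $X_G(G^mT)=G^m$ vanishes on $D$. Hence $G^m\{T,I\}$ restricts to $(2m-1)\beta a'/p_1$. By the Jacobi identity, $\{T,I\}\in\cE$. We may therefore replace $T$ by
\[
	T-\frac{\{T,I\}}{(2m-1)I'},
\]
which has a pole of lower order. After finitely many steps $T$ is regular along $D$. Then $a$, $a'/p_1$ and $T|_D$ are independent, since $X_GT=1$.
\end{proof}

\subsection{Orthogonality}

\begin{proposition}\label{prop:orthogonal}
The null vector fields $\nabla u$ of the polar divisors are mutually orthogonal.
\end{proposition}

\begin{proof}
Suppose that $\{P_1=0\}$ and $\{P_2=0\}$ are polar and that $g(du_1,du_2)\ne0$.

\emph{Step 1: The metric is a warped product.} Proposition~\ref{prop:factors}, applied to $J$, shows that $\{P_1,P_2\}$ vanishes on $\{P_1=P_2=0\}$. So $\nabla u_1$ and $\nabla u_2$ span an integrable distribution. Let $y$ denote $n-2$ independent first integrals of it. In the coordinates $(u_1,u_2,y)$,
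\[
	H=\Lambda(u_1,u_2,y)\,p_1p_2+H_0,
\]
where $H_0$ does not involve $p_1$ and $p_2$. The two divisors are $D=\{p_2=0\}$ and $\{p_1=0\}$. As $X_H$ is tangent to both, $H_0$ depends only on $(y,p_y)$.

On $D$, the field $X_{P_1}$ is a multiple of $\partial/\partial u_2$. Write $J=p_2^m\kappa+O(p_2^{m+1})$ with $\kappa\ne0$ independent of $p_2$. By Proposition~\ref{prop:factors}, $\partial\kappa/\partial u_2=\mu\kappa$ for a function $\mu$ of position. The coefficient of $p_2^m$ in $\{H,J\}=0$ reads
\[
	\{H_0,\kappa\}+p_1\Bigl(\Lambda\mu-m\frac{\partial\Lambda}{\partial u_2}\Bigr)\kappa=0.
\]
Comparing degrees in $p_1$, we get $\mu=m\,\partial\log\Lambda/\partial u_2$ and $\{H_0,\kappa\}=0$. Differentiating the latter in $u_2$ gives $\{H_0,\mu\}=0$. So $\partial\log\Lambda/\partial u_2$ is independent of $y$, and by symmetry so is $\partial\log\Lambda/\partial u_1$. Hence
\[
	H=H_0(y,p_y)+\rho(y)\,G,\qquad G=\lambda(u_1,u_2)\,p_1p_2.
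\]
In particular, $G$ is an integral.

\emph{Step 2: Every integral is annihilated by a power of $X_G$.} Let $K\in\cR$ have order $l$ along $D$. By Proposition~\ref{prop:polar}(ii), $X_G(K/G^l)$ vanishes on $D$. So $X_G$ raises the order of integrals along $D$, and likewise along $\{p_1=0\}$. Thus $X_G^jK$ is divisible by $(p_1p_2)^j$. Its degree is at most $\deg K+j$, so it vanishes for $j>\deg K$.

\emph{Step 3: A contradiction.} The integrals of $G$ of bounded degree form a finite-dimensional space, being sums of Killing tensors. By induction on $j$, the same holds for the kernel of $X_G^j$ in bounded degree. Hence each $K\in\cR$ is a finite sum
\[
	K=\sum_if_i\,h_i(y,p_y)
\]
with $f_i$ in the ring $\cW$ of Lemma~\ref{lem:surface} and linearly independent $h_i$. A vector field in the variables $u_1,u_2,p_1,p_2$ that annihilates $\cW$ therefore annihilates $\cR$. It is then proportional to $X_H$, and so it is zero. Thus $\cW$ contains four independent functions, and Lemma~\ref{lem:surface} applies.

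As the $h_i$ are linearly independent, the order $l$ of $K$ along $D$ is the least of the orders of the $f_i$, and $(K/G^l)|_D=\sum_i(f_i/G^l)|_D\,h_i$. Finitely many elements of $\cF_D$ are therefore rational functions, with coefficients depending on $(y,p_y)$, of finitely many elements of the residue field in the lemma. Together with three independent elements, the latter generate the function field of an irreducible hypersurface in $\C^4$. They map $(u_1,u_2,p_1)$-space locally biholomorphically into this hypersurface.

By Lemma~\ref{lem:tame}(ii), the foliation $(y,p_y)=\mathrm{const}$ of $D$ is tame for $\cF_D$. Together with $u_1=\mathrm{const}$ it generates the tangent bundle. This contradicts Proposition~\ref{prop:polar}(i).
\end{proof}

\section{Algebraic coordinates}\label{sec:algebraic}

\subsection{Systems without polar divisors}\label{sec:holomorphic}

Up to integer factors, the coefficients of a polynomial $K$ in new coordinates $z^1,\dots,z^n$ are the functions
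\begin{equation}\label{eq:coefficients}
	f=\{\cdots\{\{K,z^{a_1}\},z^{a_2}\},\dots,z^{a_r}\}\big|_{p=0},\qquad r\ge0.
\end{equation}

\begin{proposition}\label{prop:algebraic}
If a holomorphic superintegrable system has no polar divisor, then the field generated by its coefficients contains coordinates $z^1,\dots,z^n$ in which the coefficients of every integral are algebraic over $\C(z)$.
\end{proposition}

\begin{proof}
\emph{Step 1: $Y$ projects to the base.} Apply Lemma~\ref{lem:residues} at infinity, which is allowed by Proposition~\ref{prop:siegel}(i). We obtain $t\in\cF$ of negative degree and $a_1,\dots,a_{2n-2}\in\cF$ of degree zero, with functionally independent leading forms. Consider $Yt/t=\delta t/t$ and $Ya_i=\delta a_i$ as linear equations for the components of $Y$ in the frame $\partial/\partial x^i$, $p_1\,\partial/\partial p_i$. All entries have degree at most zero, and the degree zero part of the matrix has full rank. So we can choose $Y$ such that its $x$-component $\nu$ has degree at most zero.

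Put $q^i=g^{ij}p_j$. The bivector $2\nu\wedge q$ is a component of $Y\wedge X_H$. Hence it is a polynomial, of degree at most one, and its wedge product with $q$ vanishes. The Koszul complex of $q^1,\dots,q^n$ is exact at bivectors, since $n\ge3$. Therefore $\nu\wedge q=\xi\wedge q$ with $\xi\in(k')^n$ independent of $p$. After adding a multiple of $X_H$ to $Y$, we have $\nu=\xi$.

\emph{Step 2: $Y=X_S$ for $S=\xi^ip_i$.} The difference $Y-X_S=\sum\beta_i\,\partial/\partial p_i$ is vertical. The corresponding form $\sigma+dS=\sum\beta_i\,dx^i$ is closed on the energy levels. So the $\beta_i$ are invariant under rotations of the fibres, and in particular they are even in $p$.

On the other hand, the reflection $p\mapsto-p$ preserves $\cR$ and $X_S$ and commutes with $\delta$. It therefore changes $Y-X_S$ by a vertical field that annihilates $\cR$, that is, by zero. This means that the $\beta_i$ are odd. Hence they vanish, and $\delta-X_S$ annihilates $\cR$.

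\emph{Step 3: The coordinates.} Since $X_H$ is not vertical, we may assume that $K_1,\dots,K_n$ are independent as functions of $p$. For $\alpha>n$, the polynomial relations over $k'$ between $K_1,\dots,K_n,K_\alpha$ are the multiples of a single relation
\begin{equation}\label{eq:relation}
	\Phi_\alpha(K_1,\dots,K_n,K_\alpha)=0.
\end{equation}
Normalise $\Phi_\alpha$ so that one of its coefficients is $1$. All its coefficients then lie in the field generated by those of the system. Applying $\delta-X_S$ to \eqref{eq:relation} gives a relation with a proper subset of the same monomials, which must be trivial. So each coefficient $c$ of $\Phi_\alpha$ satisfies $\delta c=\xi^i\partial_ic$.

Suppose that a vector field $\zeta$ on the base annihilates all these $c$. Add a vertical field to it so that the sum annihilates $K_1,\dots,K_n$. By \eqref{eq:relation} the sum annihilates all $K_\alpha$, so it is proportional to $X_H$. As $\zeta$ is independent of $p$, it follows that $\zeta=0$. Hence $n$ of the functions $c$ form a coordinate system $z^1,\dots,z^n$.

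\emph{Step 4: Algebraicity.} The operator $\delta-X_S$ is a derivation of the Poisson bracket, preserves homogeneity in $p$, and annihilates the $z^a$ and every integral $K$. It therefore annihilates the functions \eqref{eq:coefficients}. Thus
\[
	\delta f=\xi^i\partial_if=\sum_a\frac{\partial f}{\partial z^a}\,\delta z^a,
\]
and $f$ is algebraic over $\C(z)$ by~\ref{D1}.
\end{proof}

\subsection{Real metrics}

A superintegrable system can be defined over any differential field $k_1$. We require that $K_\alpha\in k_1[p]$, that $\{H,K_\alpha\}=0$, and that the Jacobian matrix of the $K_\alpha$ has rank $2n-1$. This generality yields both the degree bound and the passage to smooth systems. Below, an order on $k_1$ need not be related to the derivations.

\begin{proposition}\label{prop:ordered}
There is a number $N=N(n,d)$ with the following property. Consider a superintegrable system of order at most $d$ over an ordered differential field $k_1$, with positive definite metric. Then there are $z^1,\dots,z^n\in k_1$ with $\det(\partial_iz^a)\ne0$ such that each element \eqref{eq:coefficients} with $K=K_\alpha$ satisfies $\Psi(z,f)=0$ for a non-zero polynomial $\Psi$ of degree at most $N$ with constant coefficients.
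\end{proposition}

\begin{proof}
We first ignore the bound. We may assume that $k_1$ is generated, as a differential field, by the coefficients of the system. By~\ref{D2} we can regard the system as holomorphic, with $k_1\subset k$.

Let $(t_b)$ be a transcendence basis of $k_1$ over its constants. By \ref{D1} and~\ref{D3}, the $\delta t_b$ are linearly independent over $k$. Moreover, $Y\wedge X_H$ is a finite sum $\sum_b(\delta t_b)B_b$ with bivectors $B_b$ over $k_1(p)$. Let $\Pi\in k_1[p]$ be the least common denominator of the $B_b$. Its irreducible factors over $k$ define precisely the polar divisors. So the vector $\partial\Pi/\partial p$ is a linear combination of their vectors $\nabla u$, and Proposition~\ref{prop:orthogonal} gives
\[
	g_{ij}\frac{\partial\Pi}{\partial p_i}\frac{\partial\Pi}{\partial p_j}=0.
\]
Evaluating at all $p\in k_1^n$ and using positivity, we find that $\Pi$ is independent of $p$. Hence there is no polar divisor, and Proposition~\ref{prop:algebraic} applies. By~\ref{D3}, the resulting relations can be taken over the constants of $k_1$.

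For fixed $n$ and $d$, the hypotheses are first-order statements in the language of ordered differential fields, with a constant symbol for each coefficient. For fixed $N$, so is the conclusion. We have shown that every model of the hypotheses satisfies the conclusion for some $N$. By the Compactness Theorem of first-order logic, one $N$ serves for all models.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{thm:main}
Consider a smooth superintegrable system of order at most $d$ on a Riemannian manifold of dimension $n\ge3$. Every point of an open and dense subset has a chart $z$ in which each coefficient $f$ of the system satisfies
\begin{equation}\label{eq:regular}
	\Psi_f(z,f)=0,\qquad\frac{\partial\Psi_f}{\partial f}(z,f)\ne0
\end{equation}
for a real polynomial $\Psi_f$ of degree at most $N(n,d)$.
\end{theorem}

\begin{proof}
In an arbitrary chart, the coefficients and their derivatives generate a countable ring over $\mathbb Q$. The boundary of the zero set of each element is nowhere dense. By Baire's Theorem, the points $x_0$ that lie on none of these boundaries are dense. At such a point each element of the ring is either non-zero or has zero germ. The quotients of the germs therefore form a differential field $k_1$ of smooth germs. It is ordered by the value at $x_0$, and its constants are real numbers.

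Apply Proposition~\ref{prop:ordered} and choose each $\Psi_f$ of least degree. Then $\det(\partial_iz^a)$ and $(\partial\Psi_f/\partial f)(z,f)$ are non-zero elements of $k_1$, so they do not vanish at $x_0$. The set of points that have such a chart is open.
\end{proof}

\begin{theorem}\label{thm:lorentz}
Consider a smooth superintegrable system on a Lorentzian manifold of dimension $n\ge3$. Near every point of an open and dense subset, either its coefficients are algebraic in a suitable chart, or there is a foliation by totally geodesic null hypersurfaces along whose null generators $V$ is constant.
\end{theorem}

\begin{proof}
Define $k_1$ and $\Pi$ as in the last two proofs. If $\Pi$ is independent of $p$, we are in the first case. Otherwise, by Proposition~\ref{prop:orthogonal}, the values of $\partial\Pi/\partial p$ on $k_1^n$ span a non-zero totally null subspace of $k_1^n$. In Lorentzian signature this is a line, spanned by some $\xi\in k_1^n$. Then $\{\xi^ip_i=0\}$ is the only polar divisor. By \eqref{eq:kundt}, $\xi$ is null, $\xi^\perp$ is integrable and totally geodesic, and $\xi V=0$. These are differential identities in $k_1$, so they hold for the smooth germs.
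\end{proof}

\subsection{Analyticity}

Theorem~\ref{thm:main} leaves out a closed nowhere dense set. The uniform degree bound allows us to cross it.

\begin{lemma}\label{lem:ode}
Let $f$ be a smooth real function on an open interval. If for some $N$ the Wronskian of the functions $f^i\dot f^j$, $i+j\le N$, vanishes identically, then $f$ is analytic.
\end{lemma}

\begin{proof}
Collect these functions into a vector, and let $W(t)$ be the span of all its derivatives of order at least zero at $t$. Formal power series with zero Wronskian are linearly dependent, so $W(t)$ is a proper subspace. Let $I$ be a component of the open set where $\dim W$ is maximal. Over $I$, $W$ is a smooth bundle stable under differentiation, and hence constant. So $\Psi(f,\dot f)=0$ on $I$ for a polynomial $\Psi\ne0$.

Let $t_0$ lie in the closure of $I$, and consider a small one-sided neighbourhood of $t_0$ in $I$. Near $(f(t_0),\dot f(t_0))$ and off the line $f=f(t_0)$, the curve $\Psi=0$ consists of finitely many disjoint graphs $\dot f=\varphi(f)$. Each $\varphi$ is a convergent Puiseux series in $|f-f(t_0)|$, and it is zero either everywhere or nowhere.

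Suppose that $f$ leaves the value $f(t_0)$ at a time $t_1$. It then follows one graph with $\varphi\ne0$, so it is monotone and does not return. In particular, $f$ is constant between $t_0$ and $t_1$. Separating variables shows that beyond $t_1$ the function $f$ is a non-constant convergent Puiseux series in $|t-t_1|$. As $f$ is smooth, this is a power series, and $t_1=t_0$.

So in every case $f$ equals its Taylor series at $t_0$ on the chosen side. Thus $f$ is analytic on $I$, and $W(t_0)$ equals the value of $W$ on $I$. Hence $I$ is closed, and it is the whole interval.
\end{proof}

\begin{theorem}\label{thm:analytic}
For a smooth superintegrable system on a Riemannian manifold of dimension $n\ge3$, the metric and the potential are real analytic in normal coordinates around every point.
\end{theorem}

\begin{proof}
Rescaling the momenta shows that $H_\varepsilon=g^{ij}p_ip_j+\varepsilon V$ is superintegrable of the same order $d$ for all $\varepsilon>0$. Take a trajectory of $H_\varepsilon$ with $p\ne0$ and a solution $\eta$ of the variational equation along it with $dH_\varepsilon(\eta)=0$. Let $f(t)$ be either the value of $V$ or the squared length of the projection of $\eta$ to the base. We claim that the Wronskian in Lemma~\ref{lem:ode} vanishes, with an $N$ depending only on $n$ and $d$.

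First work over a chart of Theorem~\ref{thm:main}, where the $dK_\alpha$ are independent. There $\eta=X_K$ for a constant linear combination $K$ of the $K_\alpha$. So $f$ and $\dot f$ are restrictions of algebraic functions of bounded degree on phase space. By elimination, the $2n+1$ functions $f,\dot f,K_\alpha$ satisfy a non-trivial polynomial relation of bounded degree. For generic values of the $K_\alpha$ this is a non-trivial relation between $f$ and $\dot f$ along the trajectory. The claim now follows everywhere by continuity in the initial data and in $\varepsilon$, including $\varepsilon=0$.

By Lemma~\ref{lem:ode}, the potential and the squared lengths of normal Jacobi fields are analytic along every geodesic. Together with the Gauss Lemma, this shows that in normal coordinates $V$ and $g_{ij}$ are analytic on every line through the origin.

A smooth function with this property is analytic near the origin; we recall the classical argument, cf.\ \cite{BS}. Let $h_j$ be the homogeneous terms of its Taylor series. By Baire's Theorem, $|h_j|\le c^j$ for all $j\ge1$ on some open subset of the unit sphere. By Bernstein's growth inequality for polynomials, the same holds on the complex unit ball with a larger $c$. So the series converges near the origin, and its sum agrees with the function on each line.
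\end{proof}

\section{The variety of superintegrable systems}\label{sec:variety}

\begin{definition}
A point is \emph{regular} if it has a chart as in Theorem~\ref{thm:main}. The \emph{classification space} $\mathcal C_{n,d}$ is the set of isomorphism classes of germs, at a regular point with an orthonormal frame, of smooth Riemannian superintegrable systems of dimension $n$ and order at most $d$.
\end{definition}

By Theorem~\ref{thm:main}, every system is represented in $\mathcal C_{n,d}$ at an open and dense set of points. The group $\mathrm O(n)$ acts by changing the frame. Our second main result reads as follows.

\begin{theorem}\label{thm:variety}
Let $n\ge3$ and $d\ge2$.
\begin{enumerate}
\item There are a quasi-affine real variety $\mathcal S$ and a surjection $\mathcal S\to\mathcal C_{n,d}$ under which every Taylor coefficient of the system in normal coordinates is a regular function on $\mathcal S$.
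\item For some $r=r(n,d)$, the $r$-jet in normal coordinates identifies $\mathcal C_{n,d}$ with an invariant semi-algebraic subset of a finite-dimensional representation of $\mathrm O(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may centre each chart at its base point. For each coefficient $f$, take as data a polynomial $\Psi_f$ of degree at most $N(n,d)$ and a value $f(0)$ satisfying \eqref{eq:regular} at $z=0$. Add an invertible matrix $e$ with $g^{ij}(0)=\sum_ae^i_ae^j_a$, which represents the frame. These data form a quasi-affine variety. By the Implicit Function Theorem each of its points defines analytic germs $f$, whose Taylor coefficients are regular functions of the data.

The equations $\{H,K_\alpha\}=0$ are therefore Zariski closed conditions. Functional independence is Zariski open, as it says that some Taylor coefficient of some minor is non-zero. Let $\mathcal S$ be the resulting locally closed subset. It maps onto $\mathcal C_{n,d}$. The Taylor coefficients of the exponential map are polynomial in $e$, $1/\det e$ and the Taylor coefficients of $g^{ij}$. This proves (i).

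The pairs of points with equal $r$-jets in normal coordinates form a descending chain of Zariski closed subsets of $\mathcal S\times\mathcal S$. The chain stabilises at some $r$. As the germs are analytic, the $r$-jet is then injective on $\mathcal C_{n,d}$. It is equivariant, and its image is semi-algebraic by the Tarski--Seidenberg Theorem.
\end{proof}

\section{The Kepler equation of a superintegrable system}\label{sec:kepler}

In the charts of Theorem~\ref{thm:main}, the equations $K_\alpha=\mathrm{const}$ exhibit the generic trajectories as algebraic curves. Our third main result describes their parametrisation. For certain separable systems, a related reduction of abelian integrals by addition theorems appears in the work of Tsiganov \cite{Ts}.

\begin{theorem}\label{thm:kepler}
Over a chart as in Theorem~\ref{thm:main}, near a generic point of phase space, there is a function
\[
	\tau=f_0+\sum_{j=1}^mc_j(H)\log f_j\qquad\text{with}\qquad\{H,\tau\}=1.
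\]
Here the $f_j$ are complex algebraic functions of $(z,p)$ and the $c_j$ are complex algebraic functions of one variable.
\end{theorem}

\begin{proof}
The even and odd parts of an integral are integrals, so we may assume that each $K_\alpha$ is even or odd in $p$. Let $E$ be an indeterminate, $C$ the algebraic closure of $\C(E)$ and $k_0$ the algebraic closure of $C(z)$. Let $L$ be the function field of the quadric $H=E$ over $k_0$. It is algebraic over $\C(z,p)$, and $p\mapsto-p$ acts on it. A smooth quadric of positive dimension is rational, so $L=k_0(w_1,\dots,w_{n-1})$.

We first take differentials with $E$ held constant. The functions $z^1,K_2,\dots,K_{2n-1}$ form a transcendence basis of $L$ over $C$. For $\theta=p_i\,dz^i$, the closed form $d\theta$ has $X_H$ in its kernel. Hence
\[
	d\theta=\sum\omega_{\alpha\beta}\,dK_\alpha\wedge dK_\beta
\]
with $\omega_{\alpha\beta}\in L$ algebraic over $C(K)=C(K_2,\dots,K_{2n-1})$. Restricting $\theta$ to a generic hypersurface $z^1=\mathrm{const}$ gives a primitive of the right-hand side over a finite extension of $C(K)(\omega_{\alpha\beta})$. Take its normalised trace to $C(K)(\omega_{\alpha\beta})$, and then its odd part. As $d\theta$ is odd, we obtain an odd form $\theta'=\sum\theta'_\alpha\,dK_\alpha$ with $d\theta'=d\theta$, whose coefficients lie in $L$ and are algebraic over $C(K)$.

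The form $\theta-\theta'$ is closed. On the fibres $z=\mathrm{const}$ it is a closed rational form in $w$. There it is the differential of
\[
	W'=h_0+\sum_jb_j\log h_j
\]
with $h_0\in L$, $b_j\in k_0$ and pairwise non-proportional irreducible $h_j\in k_0[w]$. The difference $\theta-\theta'-dW'$ is closed and involves only the $dz^i$, so its coefficients are independent of $w$. The $\log h_j$ are linearly independent over $k_0$ modulo rational functions of $w$. It follows that $db_j=0$, that is, $b_j\in C$. The difference then has coefficients in $k_0$, so it is even. Taking odd parts, we find $\theta-\theta'=dW$, where $W$ is an algebraic function plus a $C$-linear combination of logarithms of algebraic functions.

Now let $E=H$ vary, and use $(z^1,K_2,\dots,K_{2n-1},E)$ as coordinates on phase space. Then
\[
	\theta=\theta'+dW-\tau\,dE,\qquad\tau=\frac{\partial W}{\partial E}-\theta\Bigl(\frac\partial{\partial E}\Bigr),
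\]
and $\tau$ has the stated form. Apply $d$ and contract with $X_H$. Since $\iota_{X_H}d\theta=-dE$ and $\iota_{X_H}d\theta'=0$, we obtain $X_H\tau=1$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The Kepler system}

For $H=|p|^2-1/r$ with $r=|x|$, Cartesian coordinates are algebraic. A function as in Theorem~\ref{thm:kepler} is
\[
	\tau=\frac{x\cdot p}{2H}-\frac1{4H^{3/2}}\log\bigl(1+2Hr+2\sqrt H\,x\cdot p\bigr).
\]
For negative energy, $\tau=t-t_0$ is Kepler's equation.

\subsection{Central potentials}

For any smooth function $V$, the Hamiltonian $|p|^2+V(r)$ and the angular momenta provide $2n-2$ independent integrals. So the number $2n-1$ cannot be lowered in Theorems~\ref{thm:main}, \ref{thm:analytic} and~\ref{thm:variety}.

\subsection{Plane waves}

For an arbitrary smooth function $h$, consider the Lorentzian Hamiltonian
\[
	H=2p_up_v+\sum_{i=1}^{n-2}\bigl(p_i^2+h(u)\,x_i^2\,p_v^2\bigr).
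\]
Let $a$ run through a basis of solutions of $a''+ha=0$. Then
\[
	H,\qquad p_v,\qquad a(u)p_i-a'(u)x_ip_v,\qquad p_v\Bigl(2vp_v+\sum_ix_ip_i\Bigr)-uH
\]
are $2n-1$ independent integrals. They are known in general relativity; see \cite{KT,KS}.

The Ricci tensor is a non-zero constant multiple of $h(u)\,du^2$, and $u$ is an affine parameter on generic geodesics. If the system were algebraic in some chart, then $h$ and $h'$ would be algebraically dependent, by the elimination used in the proof of Theorem~\ref{thm:analytic}. This fails for $h=\exp(u^2)$. So definiteness is necessary in Theorem~\ref{thm:main}, and the second alternative in Theorem~\ref{thm:lorentz} cannot be omitted.

\end{document}
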